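\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\dv}{{\rm div}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bR}{{\bf R}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cW}{{\cal W}}
\newcommand{\Wr}{W_{\rm reg}}
\newcommand{\I}{\sqrt{-1}\,}
\newcommand{\db}{\overline{\partial}}

\title{Heat kernels, b-stability and the K\"ahler-Einstein problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

This paper concerns the existence theorem for K\"ahler-Einstein metrics
which Donaldson stated in \cite{D}, when he introduced b-stability.
It has three aims.
\begin{itemize}
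\item To prove that theorem with no use of Gromov-Hausdorff limits or their
regularity theory.
\item To give, as the main step, a short direct proof of Tian's partial
$C^0$ estimate.
\item To replace the uniform estimate of Chow numbers required in \cite{D}
by a convexity argument.
\end{itemize}

\begin{thm}
Let $X$ be a Fano manifold of dimension $n$, with K\"ahler metrics
$\omega_i\in 2\pi c_1(X)$ such that
$\max_X|\Ric(\omega_i)-\omega_i|_{\omega_i}\to0$.
If $X$ is b-stable then it has a K\"ahler-Einstein metric.
\end{thm}

Theorem 1 of \cite{D} is the case when $n=3$, the automorphism group is
finite, and all covariant derivatives of $\Ric(\omega_i)-\omega_i$ also tend
to zero. It is deduced there from four hypotheses. The hardest of these
rests on volume estimates for the region of large curvature, due to
Chen and Donaldson \cite{CD} and Cheeger and Naber \cite{CN}.

Later work offers another route, through the partial $C^0$ estimate. This
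was proved under two-sided Ricci bounds by Donaldson and Sun \cite{DS}, and
under a lower bound by Chen and Wang \cite{CW} (for Fano manifolds) and by
Liu and Sz\'ekelyhidi \cite{LS}. See also \cite{JWZ} for almost
K\"ahler-Einstein sequences, \cite{CDS,T2} for the application to
K-stability, and \cite{GSS} for a recent extension. Both routes, in every
version known to us, depend on the structure theory of limit spaces founded
by Cheeger, Colding and Tian: tangent cones, $\epsilon$-regularity and the
size of singular sets.

We replace that theory by two short lemmas. The first uses the heat kernel
of a circle bundle to trivialise a power of the line bundle over a ball.
The second is a Bochner inequality, which puts the connection into nearly
standard form. A power of the heat kernel is then an almost holomorphic
section. Apart from textbook material, we use only the results stated in
(2.2). From \cite{D} we take only definitions.

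Much of the surrounding argument is adapted from earlier work. Correcting an
almost holomorphic peak section by H\"ormander's estimate is the method of
\cite{T1,DS}. Finding a good scale from a monotone entropy comes from
Perelman \cite{P} and Ni \cite{Ni}. Section 4 is a version, without a limit
metric space, of arguments of Donaldson and Sun \cite{DS} and of C.~Li
\cite{Li1}, to whom the use of Skoda's theorem is due. Proposition 4 is an
instance of the known minimising property of the CM degree (see \cite{Ha}
and its references), and our use of convexity to prove it follows Berman
\cite{Bm2}.

Section 2 recalls the definitions, Section 3 proves the partial $C^0$
estimate and Section 4 constructs a limiting variety $W$. In Section 5 we
show that $W$ destabilises $X$ unless it is isomorphic to $X$.

\section{Basic definitions}

\subsection{b-stability}

Let $L=K_X^{-1}$, $V_k=H^0(X,L^k)$ and $N_k=\dim V_k$. Take $k$ so that
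$V_k$ generates $\bigoplus_p V_{pk}$, and embed $X$ in $\bP(V_k^*)$.
Let $W$ be a scheme in the closure of the orbit of $X$ in the Hilbert scheme,
but not in the orbit. An {\it arc} $\Gamma$ through $W$ is given by a
holomorphic map $g$ from a punctured disc to $SL(V_k^*)$, meromorphic at $0$,
such that $g(t)X\to W$ as $t\to0$. Such arcs always exist.

Write $\nu(\Gamma)$ for the order of pole of $g(t)$ applied to the Chow form
of $X$. We can factor $g$ as $g_1\,{\rm diag}(t^{\lambda_a})\,g_2$, with
$g_1,g_2$ holomorphic and invertible at $0$. We call the integers $\lambda_a$
the {\it weights} of $\Gamma$, and put
$$|\Gamma|=\max_a|\lambda_a|,\qquad
\Psi(W)=\sup_\Gamma\ \nu(\Gamma)/|\Gamma|.$$

The limit $W$ is {\it admissible} if it has a generically reduced component
$B$ carrying more than half its degree. A {\it descendant} at the power $p$
is formed from the degeneration defined by an arc. One re-embeds the nonzero
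fibres by those meromorphic sections of $\cO(p)$ whose poles lie in the other
components of $W$, and takes the new limit. A {\it web of descendants} at
multiplicity $m$ is a sequence of admissible limits
$W'_p\subset\bP(V_{pm}^*)$ in which $W'_{pq}$ is a descendant of $W'_p$ at the
power $q$. It is {\it destabilising} if
$$F_b=\limsup_{p\to\infty}\ p^{1-n}\Psi(W'_p)\le0 .$$
The manifold $X$ is {\it b-stable} if for all large $m$ there is no
destabilising web at multiplicity $m$.

We need only the simplest case. Suppose that $W\subset\bP(V_m^*)$ is reduced
and irreducible, and that its homogeneous coordinate ring has dimension
$N_{pm}$ in each degree $p$. Then $B=W$ and no modification takes place, so
the Veronese embeddings of $W$ form a web of descendants.

\subsection{Background}

Our Laplacian is $\Delta=\dv\,{\rm grad}$. A Hermitian line bundle has
curvature form $\omega$ if, in a local unit frame, its connection is
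$d-\I a$ with $da=\omega$. We put $d^cf=-df\circ J$, so that
$df+\I d^cf=2\partial f$. A Hermitian metric on $K_X^{-1}$ is the same thing
as a volume form. In particular, sections $\sigma=(\sigma_a)$ of $K_X^{-k}$
with no common zero define a volume form
$|\sigma|^{-2/k}=(\sum|\sigma_a|^2)^{-1/k}$.
We use the following results.

\begin{enumerate}
\item[(A)] {\it Heat kernels} \cite{CY,LY}. On a closed manifold with
$\Ric\ge-1$ the heat kernel satisfies $P_2(x,x)\ge c$, and
$\|\nabla e^{\Delta}u\|_\infty\le C\|u\|_\infty$. If $\Ric\ge0$ and the
dimension is $2n$ then, with $d=d(x,y)$,
$$(4\pi t)^{-n}e^{-d^2/4t}\le P_t(x,y)\le
\frac{C\,e^{-d^2/5t}}{{\rm Vol}\,B(x,\sqrt t)}.$$
The constants depend only on the dimension.

\item[(B)] {\it Entropy} (\cite{Ni}, Theorems 0.1 and 0.2). In the second
situation of (A), write $P_t(x,\cdot)=(4\pi t)^{-n}e^{-f}$ and
$\cW(t)=\int(t|\nabla f|^2+f-2n)P_t$. Then
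$$\cW\le0,\qquad \cW'\le-2t\int|\nabla^2f-g/2t|^2P_t.$$

\item[(C)] {\it H\"ormander's estimate} \cite{Dem}. On a compact K\"ahler
manifold, take a Hermitian holomorphic line bundle whose curvature form plus
$\Ric(\omega)$ is at least $\omega/2$. Then any Lipschitz section $\sigma$
lies within $L^2$ distance $2\|\db\sigma\|_{L^2}$ of its holomorphic
projection.

\item[(D)] {\it Skoda's division theorem} \cite{Sk}. On a projective
$n$-fold, let $g=(g_a)$ be holomorphic sections of a line bundle $G$ with no
common zero, and let $M$ be a Hermitian line bundle of semipositive
curvature. Any holomorphic section $s$ of $K\otimes G^{n+2}\otimes M$ is
$\sum g_as_a$, with $s_a$ holomorphic and
$\int\sum|s_a|^2|g|^{-2n-2}\le(n+1)\int|s|^2|g|^{-2n-4}$.

\item[(E)] {\it The Evans-Krylov estimate}, in the form of \cite{Wa}. For a
smooth strictly plurisubharmonic function $\phi$ on a ball in $\bC^n$, bounds
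on $|\phi|$, on $\Delta\phi$ and on the $C^1$ norm of
$\log\det(\phi_{a\bar b})$ give an interior $C^{2,\alpha}$ bound.

\item[(F)] {\it Berndtsson's convexity theorem} \cite{Be}. Let $e^{-\phi_u}$,
$u\in\bR$, be continuous volume forms on a Fano manifold. If the local weights
$\phi_{{\rm Re}\,\zeta}(z)$ are plurisubharmonic in $(z,\zeta)$ then
$-\log\int e^{-\phi_u}$ is convex in $u$.
\end{enumerate}

\section{Construction of holomorphic sections}

In this section $(X,g,\omega)$ is any compact K\"ahler $n$-fold with
$\Ric\ge0$ and diameter at most $D$, and $L$ is a Hermitian holomorphic line
bundle with curvature form $\omega$. Positive constants $c,C$ depend only on
$n,D$ and may change from line to line.

\begin{thm}
There are $k_0$ and $c$, depending only on $n,D$, such that for each $x\in X$
there is a holomorphic section $s$ of $L^{k_0}$ with $\|s\|_\infty\le1$ and
$|s(x)|\ge c$.
\end{thm}

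The volume of $X$ is at least $(2\pi)^n/n!$. By the Bishop-Gromov inequality,
an $r$-ball has volume at most $Cr^{2n}$, and at least $cr^{2n}$ if $r\le2$.
So for $t\le2$ the upper bound in (A) becomes
$P_t\le Ct^{-n}e^{-d^2/5t}$.

\subsection{The circle bundle}

\begin{lem}
\begin{enumerate}
\item A holomorphic section $s$ of $L^k$, $k\ge1$, satisfies
$\|s\|_\infty\le Ck^{n/2}\|s\|_{L^2}$ and
$\|\nabla s\|_\infty\le Ck^{1/2}\|s\|_\infty$.
\item There is $r_0=r_0(n,D)\in(0,1]$ with the following property. For each
$x\in X$ and $r\le r_0$ there are an integer $l$ with $c\le r^2l\le C$ and a
unit frame of $L^l$ over $B(x,2r)$ whose connection form is bounded by $C/r$.
\end{enumerate}
\end{lem}

Given $r\le1$, work with the metric $r^{-2}g$ on $X$. Let $S$ be the unit
circle bundle of $L^{-1}$, with connection form $\eta$, and give it the
metric $r^{-2}g+r^{-4}\eta^2$. The fibres are geodesics of length $2\pi/r^2$.
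Up to sign, $d(r^{-2}\eta)$ is the rescaled K\"ahler form, which is parallel,
so O'Neill's formulae give $\Ric_S\ge-1/2$.

Sections of $L^l$ are functions of weight $l$ on $S$, and on these
$\Delta_S=-\nabla^*\nabla-r^4l^2$. Hence (A), applied to $S$, gives
\begin{equation}\label{grad}
\|\nabla e^{-\nabla^*\nabla}\sigma\|_\infty\le
Ce^{r^4l^2}\|\sigma\|_\infty
\end{equation}
for sections $\sigma$ of $L^l$. Let $K^l_t$ be the kernel of
$e^{-t\nabla^*\nabla}$ on $L^l$. By Kato's inequality $|K^l_t|\le P_t$, and in
the rescaled metric $P_1,P_2\le C$.

For the first item take $r^2=1/k$. Then $\nabla^*\nabla s=ns$, so
$s=e^ne^{-\nabla^*\nabla}s$. Thus
$|s(x)|\le e^nP_2(x,x)^{1/2}\|s\|_{L^2}$, and (\ref{grad}) bounds the
gradient. Scaling back gives the statement.

For the second item, expand the heat kernel of $S$ in a Fourier series at a
point over $x$. The diagonal lower bound in (A) reads
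$$c\le\frac{r^2}{2\pi}\sum_{l\in{\bf Z}}e^{-2r^4l^2}K_2^l(x,x).$$
Here $0\le K^l_2(x,x)=K_2^{-l}(x,x)\le C$. Comparing with
$\int e^{-2u^2}du$, we can fix $c_1,C_1>0$ so that, for all small $r$, the
terms with $r^2|l|\notin[c_1,C_1]$ contribute less than $c/2$. So
$K_2^l(x,x)$ has a definite positive lower bound for some $l$ with
$c_1\le r^2l\le C_1$.

The section
$\sigma=K_2^l(\cdot,x)=e^{-\nabla^*\nabla}K_1^l(\cdot,x)$ has
$|\nabla\sigma|\le C$ by (\ref{grad}). Thus $\sigma/|\sigma|$ is a unit frame,
with bounded derivative, on a ball of definite rescaled radius about $x$.
Scaling back, and replacing $r$ by a fixed multiple, proves the lemma.

\subsection{A Bochner inequality}

\begin{lem}
Let $\mu$ be a probability measure proportional to $e^{-f}d{\rm Vol}$ on a
closed manifold with $\Ric\ge0$, and put $E=\nabla^2f-g/2$. If $b$ is a
$1$-form with $\dv(e^{-f}b)=0$ then, with norms taken in $L^2(\mu)$,
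$$\int|b|\,d\mu\le2\|E\|\,\|b\|+C\|db\|.$$
\end{lem}

Identify forms with vector fields, and write $\nabla b=\Sigma+A$ with
$\Sigma$ symmetric and $A$ skew. Thus $A$ is a fixed multiple of $db$.
Commuting derivatives and using $\dv\,b=\langle b,\nabla f\rangle$ gives
$$e^f\dv(e^{-f}\nabla_bb)=|\Sigma|^2-|A|^2+(\Ric+\nabla^2f)(b,b).$$
Multiply by $\varphi=(\delta^2+|b|^2)^{-1/2}$, where $\delta>0$, and integrate
by parts. Since $\frac12\nabla|b|^2$ and $\nabla_bb$ are the two vectors
$\Sigma b\pm Ab$, the left hand side becomes
$$\int\varphi^3\big(|\Sigma b|^2-|Ab|^2\big)\,d\mu\le
\int\varphi|\Sigma|^2d\mu .$$
The terms in $\Sigma$ cancel. As $\varphi|b|\le1$ and $\varphi\le1/\delta$, we
are left with
$$\frac12\int\varphi|b|^2d\mu\le\int\varphi\big(|E||b|^2+|A|^2\big)d\mu
\le\|E\|\,\|b\|+\|A\|^2/\delta.$$
Now use $|b|\le\varphi|b|^2+\delta$ and let $\delta$ decrease to $\|A\|$. This
proves the lemma.

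\medskip
{\bf Remark} The usual Bochner argument leaves the term $\int E(b,b)$, which
we cannot control. The factor $\varphi$ makes $L^2$ smallness of $E$
sufficient.

\subsection{Proof of Theorem 2}

Fix $x$. Let $T$ be a large number, to be chosen in terms of $n,D$. The
constants $c,C$ below do not depend on $T$.

{\it Choice of scale.} The upper bound on the heat kernel gives $f\ge-C$, so
$-C\le\cW(t)\le0$ for $t\le1$. Put $t_1=(r_0/T)^2$ and $t_0=t_1e^{-CT^4}$.
Integrating (B), we find $t\in[t_0,t_1]$ with
$t^2\int|\nabla^2f-g/2t|^2P_t\le T^{-4}$.

From now on $g,\omega$ denote the rescaled $g/t,\omega/t$, and $B_r$ is the
$r$-ball about $x$ in this metric. Let $\mu$ be the heat kernel measure
$(4\pi)^{-n}e^{-f}d{\rm Vol}$, and let $\|\ \|$ be the norm of $L^2(\mu)$. We
have
\begin{equation}\label{scale}
\|E\|\le T^{-2},\qquad \mu(X\setminus B_T)\le Ce^{-T^2/6},\qquad
-C\le f\le d(x,\cdot)^2/4 .
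\end{equation}

{\it Choice of gauge.} Apply Lemma 1(2) with $r=T\sqrt t$. We get $l$ with
$c\le T^2lt\le C$ and a unit frame $\xi$ of $L^l$ over $B_{2T}$, whose
connection form has rescaled norm at most $C/T$. Write this form as
$lt\,a_0$. Then
$$da_0=\omega,\qquad|a_0|\le CT.$$
Take a smooth cut-off function $\chi$, equal to $1$ on $B_T$ and supported in
$B_{2T}$, with $|d\chi|\le2/T$. Put $a=\chi a_0$. Then $da-\omega$ is bounded
by $C$ and vanishes on $B_T$.

Let $\theta$ be a real function on $X$ minimising $\|a-d\theta\|$, so that
$\dv(e^{-f}(a-d\theta))=0$, and set
$$b=a-d\theta-d^cf .$$
The form $d^cf$ corresponds to $J\nabla f$, which is divergence-free and
orthogonal to $\nabla f$. Hence $\dv(e^{-f}b)=0$. Since $J$ is parallel,
$|dd^cf-\omega|\le C|E|$, so $\|db\|\le CT^{-2}$ by (\ref{scale}).

Now $b$ is orthogonal to $d\theta$ in $L^2(\mu)$, and integration by parts
gives
$$\|b\|^2=\int\langle b,a\rangle d\mu-\int\langle b,J\nabla f\rangle d\mu
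=\int\langle b,a\rangle d\mu+\int\dv(Jb)\,d\mu .$$
The function $\dv(Jb)$ involves only the skew part of $\nabla b$. So Lemma 2
yields
$$\|b\|^2\le CT\int|b|\,d\mu+C\|db\|\le CT^{-1}(\|b\|+1),$$
and therefore $\|b\|^2\le C/T$.

{\it The section.} For large $T$ we have $lt\le1$, so there is a multiple $k$
of $l$ such that $\kappa=kt$ lies in $[1,2]$. The frame $\xi^{k/l}$ of $L^k$
has connection form $\kappa a_0$. Put
$$\sigma_0=e^{\kappa(\I\theta-f)}\,\xi^{k/l},\qquad\sigma=\chi\sigma_0 .$$
Then
$$\nabla\sigma_0=-\kappa\big(2\partial f+\I(b+a_0-a)\big)\sigma_0 .$$
The term $\partial f$ has type $(1,0)$, the forms $a_0-a$ and $d\chi$ vanish
on $B_T$, and $|\sigma_0|^2=e^{-2\kappa f}\le Ce^{-f}$. So
$\int|\sigma|^2d{\rm Vol}\le C$ and
$$\int|\db\sigma|^2d{\rm Vol}\le C\|b\|^2+CT^2\mu(X\setminus B_T)\le C/T .$$

By (C), the holomorphic projection $s$ of $\sigma$ has
$\int|s-\sigma|^2d{\rm Vol}\le C/T$. By Lemma 1(1), $|s|+|\nabla s|\le C$. By
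(\ref{scale}), $|\sigma|\ge e^{-1/2}>0.6$ on $B_1$. If $|s(x)|<1/4$ then
$|s|\le1/2$ on a ball of definite radius, which forces
$\int|s-\sigma|^2d{\rm Vol}\ge c$. We fix $T$ so large that this is
impossible.

Thus $|s(x)|\ge1/4$, $\|s\|_\infty\le C$ and $k\le2/t_0$. Theorem 2 follows,
with $k_0=\lfloor2/t_0\rfloor!$ and the section $(s/\|s\|_\infty)^{k_0/k}$.

\section{The limiting variety}

We return to the situation of Theorem 1. We may suppose that
$\Ric(\omega_i)\ge\omega_i/2$. The diameters are then bounded by Myers'
theorem, and Section 3 applies uniformly in $i$. Constants are now independent
of $i$, and we pass to subsequences freely.

If $\Delta u\ge-\Theta$ for a constant $\Theta$, then
$u\le e^{\Delta}u+\Theta$. Applying this to $u-\sup u$ and using $P_1\ge c$,
we get
\begin{equation}\label{green}
\int_X(\sup u-u)\,\omega_i^n\le C\Theta .
\end{equation}
Let $\mu_i$ be the volume form of mass $1$ whose associated metric on $L$ has
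curvature form $\omega_i$. Write $\omega_i^n=ve^{u_i}\mu_i$, where
$v=(2\pi)^nc_1^n$ and $c_1^n$ is the degree of $X$. Then
$\I\partial\db u_i=\omega_i-\Ric(\omega_i)$ and $u_i$ vanishes somewhere, so
(\ref{green}) applied to $\pm u_i$ shows that $u_i\to0$ uniformly. For
nonzero $s\in V_k$ we have $\Delta\log|s|\ge-nk$, with equality away from the
zeros, so
\begin{equation}\label{log}
\int_X\log\frac{\|s\|_\infty}{|s|}\ \mu_i\le Ck .
\end{equation}

\subsection{The limiting ring}

For each $i$ and $k$, choose an orthonormal basis of $V_k$ for the $L^2$ norm
defined by $\mu_i$ (taking $1$ when $k=0$). This identifies $V_k$ with a fixed
Hermitian space $R_k=\bC^{N_k}$. Write $s_i$ for the section corresponding to
$s\in R_k$. By Lemma 1(1), the $L^2$ and supremum norms are uniformly
equivalent for each $k$. So, by a diagonal argument, we may suppose that all
the multiplication maps $R_k\times R_l\to R_{k+l}$ converge. The limits make
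$R=\bigoplus R_k$ a graded ring, in which $(ss')_i-s_is'_i\to0$ uniformly.

\begin{prop}
The ring $R$ is a finitely generated, integrally closed domain.
\end{prop}

For sections of degrees $k$ and $l$, adding two copies of (\ref{log}) gives
$\|s_is_i'\|_\infty\ge e^{-C(k+l)}\|s_i\|_\infty\|s'_i\|_\infty$. So $R$ is a
domain.

By Theorem 2 and Lemma 1(1), an orthonormal basis $g$ of $V_{k_0}$ has
$c\le|g|\le C$. For $k\ge(n+2)k_0$ apply (D) with $M=L^{k+1-(n+2)k_0}$. The
bounds are uniform in $i$, so $R_k=R_{k_0}R_{k-k_0}$. Thus $R$ is finitely
generated.

The integral closure of $R$ is graded. So it remains to take nonzero
homogeneous $s,s'$ with $s/s'$ integral over $R$, necessarily of some degree
$j\ge0$, and to show that $s\in s'R_j$. A homogeneous monic equation for
$s/s'$ gives
$$|s_i|\le C|s'_i|+o(1)$$
uniformly on $X$, as $i\to\infty$. Scale $s'$ so that $w=-\log|s'_i|\ge0$. For
large $T$ put $\chi=\min(1,(2-w/T)_+)$. Since $\Delta w$ is a fixed constant
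away from the zeros of $s_i'$,
$$\int|\nabla\chi|^2\le T^{-2}\int_{w<2T}|\nabla w|^2
=T^{-2}\int(2T-w)_+\Delta w\le C/T .$$
Once $i$ is large, $|s_i/s'_i|\le C$ on the support of $\chi$, with $C$
independent of $T$. By (C), $\chi s_i/s'_i$ is within $L^2$ distance
$CT^{-1/2}$ of a holomorphic section $q_i$. Also
$|(1-\chi)s_i|\le Ce^{-T}+o(1)$. Hence
$\|s_i-s_i'q_i\|_{L^2}\le CT^{-1/2}+o(1)$, with $q_i$ bounded. So $s$ is within
$CT^{-1/2}$ of the subspace $s'R_j$ for all large $T$, which proves the
proposition.

\medskip
Thus $W={\rm Proj}\,R$ is a normal projective variety. Fix a multiple $m$ of
$k_0$ so divisible that
\begin{itemize}
\item $R_m$ generates $\bigoplus R_{pm}$ and $V_m$ generates
$\bigoplus V_{pm}$;
\item for $p\ge1$, the line bundle $\cO_W(p)$ on $W\subset\bP(R_m^*)$ has
space of sections $R_{pm}$ and no higher cohomology.
\end{itemize}
{\it From now on $j$ and $k$ denote positive multiples of $m$.} Write $W_k$ for
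$W$ embedded in $\bP(R_k^*)$, and $X_i\subset\bP(R_m^*)$ for $X$ embedded by
the $i$th basis. The surjections ${\rm Sym}^pR_m\to R_{pm}$ defined by the
$X_i$ converge to the surjection defined by $W$, so their kernels converge.
Hence $X_i\to W_m$ in the Hilbert scheme, and likewise for each $W_k$.

\subsection{The limiting metric}

For a Hermitian matrix $A$, with operator norm $\|A\|$, let $H_A$ be the
function $\langle Az,z\rangle/|z|^2$ on projective space.

\begin{prop}
The smooth locus $\Wr$ carries a K\"ahler-Einstein metric, and an isomorphism
$\cO_W(1)\cong K^{-m}$ with the following property. If $\sigma$ is the standard
basis of $R_k$, the volume form $|\sigma|^{-2/k}$ on $\Wr$ has finite mass. Its
normalisation $\hat\mu_k$, of mass $1$, satisfies
$$\Big|\int_{W_k}H_A\,\hat\mu_k-\frac{\Tr A}{N_k}\Big|\le\epsilon_k\|A\|$$
for all $A$, where $\epsilon_k\to0$ as $k\to\infty$.
\end{prop}

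Near a point of $\Wr$ the universal family over the Hilbert scheme is smooth
over its base. So there the $X_i$ are graphs over a fixed ball in $\bC^n$,
converging to $W$. We shrink this ball as needed. Write
$\mu_i=e^{-\phi_i}d\lambda$, with $d\lambda$ Lebesgue measure, so that
$\omega_i=\I\partial\db\phi_i$.

The pointwise norm of the $i$th basis of $V_m$ is bounded above and below, and
its gradient is bounded, by Theorem 2 and Lemma 1(1). So the Fubini-Study form
on $X_i$ is at most $C\omega_i$, and $\omega_i\ge c\,\omega_{\rm Euc}$ on the
ball. Choose $s\in R_m$ which does not vanish at our point. Then
$c\le|s_i|\le C$ on the ball. Writing
$s_i=\gamma_i(\partial_1\wedge\dots\wedge\partial_n)^m$, this says that
$e^{-\phi_i}$ is comparable to $|\gamma_i|^{-2/m}$. The latter function is
subharmonic with bounded integral, so it is locally bounded above. Hence
$\omega_i^n\le C\,d\lambda$.

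It follows that $\omega_i$ is uniformly equivalent to $\omega_{\rm Euc}$, and
that $\phi_i$ and $\log|\gamma_i|$ are bounded. The functions $\phi_i,u_i$ are
bounded with bounded Euclidean Laplacians, so they are locally bounded in
$C^1$. Now apply (E) to
$$(\I\partial\db\phi_i)^n=ve^{u_i-\phi_i}d\lambda .$$
We may suppose that $\phi_i$ converges in $C^2$ and that $\gamma_i$ converges,
on each of a countable family of balls covering $\Wr$. The limits give a
K\"ahler-Einstein metric $\omega$ (smooth by Schauder theory), with volume form
$\mu=\omega^n/v$. They also give the isomorphism $\cO_W(1)\cong K^{-m}$, under
which $s_i\to s$ locally on $\Wr$ for all $s\in R_k$.

Apply (\ref{log}) to $s_i$, where $s\ne0$ vanishes on the singular set of $W$.
It shows that small neighbourhoods of the singular set have uniformly small
$\mu_i$-measure for large $i$. So $\mu$ has mass $1$, and the standard basis
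$\sigma$ of $R_k$ is orthonormal in $L^2(\mu)$.

Put $\rho_k=N_k^{-1}\sum|\sigma_a|^2$, using the metric on $K^{-1}$ defined by
$\mu$. Then
$$|\sigma|^{-2/k}=(N_k\rho_k)^{-1/k}\mu,\qquad
\int H_A\,\rho_k\,\mu=\Tr A/N_k .$$
Since $N_k\sim c_1^nk^n/n!$, Lemma 1(1) gives $\rho_k\le C$. Powers of the
sections in Theorem 2 give $\rho_k\ge c^k$. So $\rho_k^{-1/k}$ is bounded
independently of $k$, and it suffices to show that $\rho_k\to1$ in $L^1(\mu)$.
For then the total variation of $\hat\mu_k-\rho_k\mu$ tends to zero, and we
take this for $\epsilon_k$.

We use the local bound of \cite{Bm1}. At $y\in\Wr$ choose coordinates and a
holomorphic frame of $K^{-1}$ whose squared norm is $e^{-|z|^2+O(|z|^3)}$. The
mean value inequality on $|z|\le k^{-2/5}$ gives, for $s\in R_k$,
$$\int|s|^2\mu\ \ge\ (1-o(1))\,\frac{2^nn!}{v}\Big(\frac{\pi}{k}\Big)^n|s(y)|^2
=(1-o(1))\,\frac{|s(y)|^2}{N_k} .$$
Thus $\limsup\rho_k(y)\le1$. Since $\int\rho_k\mu=1$, bounded convergence gives
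$\int|\rho_k-1|\mu=2\int(\rho_k-1)_+\mu\to0$. This proves the proposition.

\section{b-stability $\Longrightarrow$ KE metric}

\begin{prop}
If $W$ is not isomorphic to $X$ then $\Psi(W_k)\le Ck^{n-2}$, with $C$
independent of $k$.
\end{prop}

Theorem 1 follows at once. If $X$ has no K\"ahler-Einstein metric then $W$ is
not isomorphic to $X$, by Proposition 2. For each multiple $k$ of $m$, the
sequence $W'_p=W_{pk}$ is a web of descendants, by the last paragraph of (2.1).
It has $p^{1-n}\Psi(W'_p)\le Ck^{n-2}/p$, so $F_b\le0$. Thus there are
destabilising webs at arbitrarily large multiplicities, and $X$ is not
b-stable.

\subsection{Proof of Proposition 3}

Let $\Gamma$ be an arc through $W_k$. Use $g(t)$ to glue the resulting flat
family over the disc to $X\times(\bP^1\setminus0)$. We get a flat projective
family $\pi:\cX\to\bP^1$ with central fibre $W$. The total space is normal
because the fibres are. The hyperplane bundle $\cL$ has $\deg\pi_*\cL=0$,
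because $\det g=1$. The Chow forms of the fibres span a line bundle over
$\bP^1$ whose degree is minus the intersection number $\cL^{n+1}$
\cite{Mu,Zh}. Hence $\nu(\Gamma)=\cL^{n+1}$.

Put $\Lambda=-K_{\cX/\bP^1}$. We claim that $m\Lambda$ is a line bundle
restricting to $\cO_W(1)$. Let $p=k/m$. Over a small disc $\cX$ deformation
retracts onto $W$, so the $p$th root $\cO_W(1)$ of $\cL|_W$ extends to a $p$th
root $\cM$ of $\cL$. On the other fibres $\cM$ is $K_X^{-m}$, since the Picard
group of a Fano manifold has no torsion. So the direct image of the reflexive
sheaf $\cM(-m\Lambda)$ is free of rank one. A generator can vanish only along
whole fibres. These are reduced and irreducible, so vanishing on one would make
the generator divisible by a function vanishing on the base. Hence it vanishes
on none, and $\cM\cong\cO(m\Lambda)$ as claimed.

Over $\Wr$ this gives an isomorphism $\cO_W(1)\cong K^{-m}$. By normality it is
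a constant multiple of the one in Proposition 2, and we scale it to agree.

Thus $\cE_j=\pi_*\cO(j\Lambda)$ is a vector bundle with fibre $R_j$ at $0$,
identified with the trivial bundle $V_j$ away from $0$. The higher direct
images vanish, by the choice of $m$ and Kodaira's theorem. So the degree of
$\cE_j$ is
$$d(j)=\chi(\cX,j\Lambda)-N_j ,$$
which is a polynomial in $j$, as is $N_j$. We have $-K_{\cX}=\Lambda+2F$, where
$F$ is a fibre. The two leading terms of Riemann-Roch, which are valid on a
normal variety, give
$$N_j=\frac{c_1^n}{n!}\Big(j^n+\frac n2j^{n-1}+\cdots\Big),\qquad
d(j)=\frac{\Lambda^{n+1}}{(n+1)!}\Big(j^{n+1}+\frac{n+1}2j^n+\cdots\Big).$$
Therefore
\begin{equation}\label{RR}
d(j)=\beta\,(j+\tfrac12)N_j+q(j),\qquad
\beta=\frac{\Lambda^{n+1}}{(n+1)c_1^n},
\end{equation}
where $q$ is a polynomial of degree at most $n-1$.

The bundles $\cL$ and $k\Lambda$ agree on each fibre, and $\deg\pi_*\cL=0$, so
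$\cL=k\Lambda-(d(k)/N_k)F$. Hence
\begin{equation}\label{chow}
\nu(\Gamma)=(n+1)c_1^nk^n\Big(k\beta-\frac{d(k)}{N_k}\Big)
=-(n+1)c_1^nk^n\Big(\frac\beta2+\frac{q(k)}{N_k}\Big).
\end{equation}

Next we bound $q$ uniformly in $\Gamma$. Near $0$, the bundle $\cE_j$ has a
frame $t^{-\lambda_a(j)}v_a(t)$, where $(v_a(t))$ is a holomorphic frame of the
trivial bundle $V_j$. Then $d(j)=\sum_a\lambda_a(j)$. The number
$\max_a\lambda_a(j)$ is the greatest order of pole along $X\times0$ of a local
section of $\cE_j$. Likewise $-\min_a\lambda_a(j)$ is the greatest order of
pole along $W$ of a local section of $V_j$. Both orders of pole are additive on
products, and both algebras $\bigoplus\cE_j$ and $\bigoplus V_j$ are generated
in degree $m$. So there are numbers $\tau_-\le\tau_+$, independent of $j$, with
\begin{equation}\label{tau}
\min_a\lambda_a(j)=j\tau_-,\qquad\max_a\lambda_a(j)=j\tau_+ .
\end{equation}
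Put $\tau=\tau_+-\tau_-$. Up to sign and a common shift, the $\lambda_a(k)$ are
the weights of $\Gamma$. So $|\Gamma|\ge k\tau/2$.

The polynomial $d(j)-\tau_-jN_j$ has degree at most $n+1$ and lies between $0$
and $\tau jN_j$. Interpolating at $j=m,2m,\dots,(n+2)m$, we see that its
coefficients are at most $C\tau$ in modulus, where $C$ depends only on $X$ and
$m$. This remains true for its coefficients in the fixed basis
$jN_j,N_j,j^{n-1},\dots,1$. By (\ref{RR}) the last $n$ of these are the
coefficients of $q$. So $|q(k)|/N_k\le C\tau/k$. The remaining point is:

\begin{prop}
For every arc through $W_k$ we have $\beta\ge0$.
\end{prop}

Given this, (\ref{chow}) yields
$\nu(\Gamma)\le C\tau k^{n-1}\le Ck^{n-2}|\Gamma|$, which is Proposition 3.

\subsection{Proof of Proposition 4}

Fix the arc and fix $j$. Extend the standard basis of $R_j$ to a local frame
$\sigma(t)$ of $\cE_j$. This embeds the fibres of $\cX$ in $\bP(R_j^*)$. It
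also gives them volume forms $\Omega_t=|\sigma(t)|^{-2/j}$, which vary smoothly
away from the singular set of $W$. Let $I_t$ be the mass of $\Omega_t$. By
Proposition 2, $I_0$ is finite and $\Omega_0/I_0=\hat\mu_j$.

\begin{lem}
$I_t\to I_0$ as $t\to0$.
\end{lem}

This is known (compare \cite{Li2}, Lemma 1), but (F) gives a proof which needs
neither resolution of singularities nor inversion of adjunction. Choose a
homogeneous polynomial $Q$, of degree $h\ge1$, vanishing on the singular set of
$W_j$ but not on $W_j$. Put $y=|Q(z)|^2/|z|^{2h}$ and
$$J_t(u)=\int\Big(1-\max(1,e^uy)^{-1/(jh)}\Big)\,\Omega_t .$$
The integrand vanishes near the singular set, so $J_t(u)\to J_0(u)$ for each
$u$. As $u$ runs over $\bR$, the function $J_0$ increases from $0$ to $I_0$.

For $t\ne0$, the number $I_t-J_t(u)$ is the mass of the volume form with weight
$$\frac1{jh}\max\big(\log|\sigma|^{2h},\ u+\log|Q(\sigma)|^2\big).$$
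So $-I_t\log(1-J_t/I_t)$ is convex in $u$, by (F). Fatou's lemma gives
$\liminf I_t\ge I_0$. Suppose that $I_t\to I\in(I_0,\infty]$ along some
sequence. Then our convex functions tend to $-I\log(1-J_0/I)$, or to $J_0$ if
$I=\infty$. The limit is a bounded, nonconstant convex function on $\bR$, which
is impossible. This proves the lemma.

\medskip
It follows that $\Omega_t/I_t\to\hat\mu_j$ weakly, as measures on projective
space. Fix a basis $\varsigma$ of $V_j$. For $t\ne0$ write
$\sigma(t)=e^AU\varsigma$, with $U=U(t)$ unitary and $A=A(t)$ Hermitian. Put
$\ell=\log(1/|t|)$ and $\tau_*=\max|\tau_\pm|$. The frame used in (\ref{tau})
shows that, as $t\to0$,
$$\Tr A=d(j)\,\ell+O(1),\qquad\|A\|=j\tau_*\ell+O(1).$$
By (F), the function
$$G(u)=-\log\int_X|e^{uA}U\varsigma|^{-2/j}$$
is convex. The value $G(0)$ is independent of $t$, and $G(1)=-\log I_t$ is
bounded by Lemma 3. So $G'(1)\ge G(1)-G(0)$ is bounded below as $t\to0$. On the
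other hand, by Proposition 2,
$$G'(1)=\frac2j\int H_A\,\frac{\Omega_t}{I_t}
\le\frac2j\Big(\frac{\Tr A}{N_j}+(\epsilon_j+o(1))\|A\|\Big).$$
Dividing by $2\ell$ and letting $t\to0$, we get
$$0\le\frac{d(j)}{jN_j}+\epsilon_j\tau_* .$$
As $j\to\infty$ the right hand side tends to $\beta$, by (\ref{RR}). This proves
Proposition 4 and completes the proof of Theorem 1.

\subsection{Miscellaneous remarks}

\begin{enumerate}
\item {\bf Cycles and schemes.} A flat limit of $X$ with underlying cycle $W_k$
contains $W_k$ and has the same Hilbert polynomial, so it equals $W_k$. Thus
Proposition 3 also holds if $\Psi$ is defined using the Chow variety.

\item {\bf Effective constants.} Donaldson and Sun ask in \cite{DS} whether
computable constants can be obtained in the partial $C^0$ estimate. Section 3
uses no compactness argument, so the numbers $k_0,c$ in Theorem 2 are
computable in principle, although $k_0$ is very large. We make no such claim
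for the multiplicity $m$ of Section 4.
\end{enumerate}

\end{document}
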